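\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newenvironment{remark}[1][Remark]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}

\newcommand{\GL}{\operatorname{GL}_2}
\newcommand{\SL}{\operatorname{SL}_2}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\AK}{\mathbf{A}_K}
\newcommand{\AF}{\mathbf{A}_F}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
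\newcommand{\NN}{\mathfrak{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Nonvanishing in thin dihedral towers]
{Nonvanishing of Rankin-Selberg $L$-functions in thin dihedral towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11F67; Secondary 11F41, 11R23, 11G40}

\begin{abstract}
Let $\pp$ be a prime of local degree $d$ in a totally real field. Cornut and
Vatsal proved that infinitely many ring class twists of a Hilbert modular
$L$-function vanish to minimal order in the dihedral $\ZZ_p^d$-tower at $\pp$.
We prove this in every $\ZZ_p^e$-subtower with $e>11d/12$. The result holds for
both root numbers, in any level and even weight, and for quadratic extensions
which need not be CM. In the ordinary weight two CM setting, it follows that
Mazur's conjecture holds for all but $O(N^{11/12})$ of the $N$ characters of a
given layer. The exponent previously available was $1-1/d$, and we show that no
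exponent below $1/2$ is possible in general. In place of Ratner's theorem, the
proof uses a sharp sixth moment bound for $\pp$-adic horocycle integrals, which
comes from decoupling for the parabola.
\end{abstract}

\maketitle

\section{Introduction}

Fix a totally real number field $F$ of degree $g$, and a quadratic extension
$K/F$ with quadratic character $\eta$. Fix also a prime $\pp$ of $F$ above a
rational prime $p$. Write $q$ for its norm and $d=[F_\pp:\QQ_p]$ for its local
degree. Let $\pi$ be a cuspidal automorphic representation of $\GL(\AF)$. The
following is our only standing assumption.

\begin{hypothesis}\label{pi}
The representation $\pi$ has trivial central character and is a discrete series
at each real place. Its base change $\pi_K$ is cuspidal.
\end{hypothesis}

By a \emph{ring class character} we mean a finite order character $\Omega$ of
$\AK^\times/K^\times\AF^\times$. The function
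$L(s,\pi\times\Omega)=L(s,\pi_K\otimes\Omega)$ is self-dual, with root number
$(-1)^k$ for some $k\in\{0,1\}$. We call $\Omega$ \emph{exceptional} if
$L^{(k)}(1/2,\pi\times\Omega)=0$, that is, if the order of vanishing at the
centre is at least two. Writing $\OO_{\pp^n}=\OO_F+\pp^n\OO_K$, we consider
\[
X=\varprojlim_n X_n,\qquad
X_n=\AK^\times/K^\times\AF^\times K_\infty^\times\widehat\OO_{\pp^n}^\times .
\]
Let $K_n/K$ be the abelian extension with group $X_n$. If $K$ is CM, then $X$ is
the product of $\ZZ_p^d$ with a finite group.

For $F=\QQ$ and $K$ imaginary, Mazur \cite{Ma} conjectured in weight two that
only finitely many characters of $X$ are exceptional. This was proved, under
conditions on the level, by Vatsal \cite{Va} and Cornut \cite{Co}. Over totally
real fields, Cornut-Vatsal \cite{CV} produce a nonexceptional character of each
large conductor $\pp^n$, with prescribed restriction to the torsion subgroup of
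$X$. When $d=1$, Galois conjugation then gives finiteness. When $d>1$, a Galois
orbit contains only $O(q^{n/d})$ characters, and a basic question remains. The
theorem of \cite{CV} shows that the $p$-adic interpolation series of Van Order
\cite{VO} are nonzero, but it allows them to vanish along any proper subtower.

To state our results, let us call \emph{flat of dimension $e$} any set
\[
\{\Omega_0\rho:\ \rho\text{ a finite order character of }\Gamma\},
\]
where $\Omega_0$ is a ring class character (of any conductor) and
$\Gamma\approx\ZZ_p^e$ is a quotient of $X$. Our first aim is to show that large
flats cannot be exceptional.

\begin{theorem}[Proposition \ref{moment}, Lemma \ref{mainterm}]\label{A}
Assume Hypothesis \ref{pi}. Every flat of dimension $e>\frac{11}{12}d$ contains
infinitely many nonexceptional characters.
\end{theorem}

No condition is placed on the level, on $\pi_\pp$, or on the splitting of $\pp$.
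If exactly $r$ real places of $F$ split in $K$, then
$\OO_K^\times/\OO_F^\times$ has rank $r$, and so $X$ has rank at least $d-r$.
Hence we also reach towers which are not CM.

\begin{corollary}
Assume Hypothesis \ref{pi} and that $d>12r$. For any ring class character
$\Omega_0$, there are infinitely many finite order characters $\rho$ of $X$ such
that $L(s,\pi\times\Omega_0\rho)$ vanishes to order at most one at $s=1/2$.
\end{corollary}

Our second aim is to bound the exceptional set itself. Here we work in the
setting of \cite{VO}, where $k$ is the same for all characters of $X$.

\begin{hypothesis}\label{ord}
The field $K$ is CM. The representation $\pi$ has parallel weight two and is
$\pp$-ordinary. Its conductor is $\NN^+\NN^-$, where $\NN^+$ is a product of
split primes with $\pp^2\nmid\NN^+$, and $\NN^-$ is a squarefree product of
inert primes other than $\pp$.
\end{hypothesis}

\begin{theorem}[\S\ref{zeros}]\label{B}
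Assume Hypotheses \ref{pi} and \ref{ord}.
\begin{itemize}
\item[(i)] The exceptional characters of $X$ lie in finitely many flats of
dimension at most $\frac{11}{12}d$. In particular, $X_n$ has
$O(|X_n|^{11/12})$ exceptional characters.
\item[(ii)] If $\pi$ corresponds to an elliptic curve $E/F$ without complex
multiplication, then
\[
\operatorname{rank}E(K_n)=k\,[K_n:K]+O\big([K_n:K]^{11/12}\big).
\]
\end{itemize}
\end{theorem}

From \cite{CV} and Monsky's theorem \cite{Mo} one obtains only the exponent
$1-1/d$, so Theorem \ref{B} is new when $d\ge13$. It then says in particular
that the interpolation series vanish on no flat of codimension one. The literal
extension of Mazur's conjecture is false, since base change produces exceptional
flats of dimension $d/2$ (Proposition \ref{example}). Thus the best exponent
valid for all $F$ lies in $[1/2,11/12]$. We do not determine it, and we do not
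classify the exceptional flats of small dimension.

We average the approximate functional equation over characters of $\Gamma$, as
in Rohrlich \cite{Ro}. This picks out the ideals in about $q^{n(1-e/d)}$ ring
classes. We therefore need a power saving in every class, with an exponent
independent of $F$. Theorem \ref{class} saves the twelfth root of the minimum of
the associated binary form. This is a quantitative relative of the mixing
conjecture of Michel-Venkatesh \cite{MV}, on which see Khayutin \cite{Kh} and
Kim \cite{Ki}. For the split analogue, Blomer-Michel \cite{BM} obtain a
logarithmic rate (cf.~\cite{As}). Polynomial rates for related unipotent flows
are due to Lindenstrauss-Mohammadi-Wang \cite{LMW}, and a $p$-adic density
theorem to Lin \cite{Lin}. We use none of these results.

Our argument instead follows the pattern of the Bombieri-Iwaniec method
\cite{BI} as revisited by Bourgain \cite{Bo}, in that it pairs a mean value
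theorem with a spacing estimate. The mean value comes from the decoupling
theorem of Bourgain-Demeter \cite{BD}, through a localization in frequency which
is familiar from Pramanik-Seeger \cite{PS}. Classes with very small minimum are
treated by a spectral gap; compare Templier \cite{Te} for the principal class.

\begin{remark}[Outline of article.]
In \S2 we express sums over a ring class as horocycle integrals. We prove the
mean value theorem in \S3, and bound the sums in \S4. Theorems \ref{A} and
\ref{B} are then proved in \S5 and \S6.
\end{remark}

\subsection{Notations}
Let $\oo=\OO_{F_\pp}$, with uniformizer $\varpi$. Put
$\OO=\OO_K\otimes_{\OO_F}\oo$ and $U_n=(\oo+\pp^n\OO)^\times$. Choose
$\theta\in\OO_K$ with $\OO=\oo+\oo\theta$, and put
$\im x=(x-\bar x)/(\theta-\bar\theta)$. Let $\psi$ be a character of $\AF/F$
with conductor $\oo$ at $\pp$. We write
\[
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
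a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad a=a(\varpi).
\]
Haar measure on $F_\pp$ gives $\oo$ volume one. A \emph{ball of level $i$} is a
coset of $\pp^i$ in $\oo$. Throughout, $n$ is large and $Q=q^n$. Implied
constants may depend on $F,K,\pp,\pi,\Omega_0,\Gamma$ and $\eps$.

\section{Ring classes and horocycle integrals}

\subsection{Lattices}
Give each plane $K\otimes_FF_v$, $v\mid\infty$, a Euclidean norm, and let
$\|\alpha\|$ be the product of these norms. Thus
$\|x\alpha\|=|N_{F/\QQ}x|\,\|\alpha\|$ for $x\in F$, and
$|N_{K/\QQ}\alpha|\ll\|\alpha\|^2$. After multiplication by a unit of $F$, any
$\alpha\in K^\times$ has length $\asymp\|\alpha\|^{1/g}$ in $K_\infty$.

\begin{lemma}\label{lattice}
Let $\Lambda\subset K$ be an $\OO_F$-lattice of covolume $\Delta$. Let
$\mu=\|\alpha_0\|$ be the minimum of $\|\cdot\|$ on $\Lambda\setminus\{0\}$.
Then $\mu\ll\Delta^{1/2}$, and $\|\alpha\|\gg\Delta/\mu$ for
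$\alpha\in\Lambda\setminus F\alpha_0$. The ball of radius $T^{1/g}$ about $0$
contains $O(1+T/\mu+T^2/\Delta)$ points of any translate of $\Lambda$, and
$O(T^2/\Delta)$ points of $\Lambda\setminus F\alpha_0$.
\end{lemma}

\begin{proof}
Multiplying by a basis of $\OO_F$ shows that the first $g$ successive minima are
$\asymp\mu^{1/g}$, and that the last $g$ are comparable to one another. By
Minkowski's theorem, these last are $\asymp(\Delta/\mu)^{1/g}$. All the claims
follow.
\end{proof}

For $\sigma\in\OO^\times$, define
\[
\Lambda_n(\sigma)=\{\alpha\in\OO_K:\ \im(\alpha\sigma^{-1})\in\pp^n\}.
\]
This lattice has index $Q$ in $\OO_K$, and depends only on $\sigma U_n$. We
write $\mu=\mu_n(\sigma)$ for its minimum, and $\alpha_0$ for a minimal vector
of length $\asymp\mu^{1/g}$. Then $1\ll\mu\ll Q^{1/2}$. Let $l$ be the largest
integer with $\alpha_0\in\pp^l\OO$. Then $q^l\ll\mu$, so that $l<n$ and
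\begin{equation}\label{short}
\alpha_0\sigma^{-1}=x_0+y_0\theta,\qquad
x_0\in\varpi^l\oo^\times,\quad y_0\in\pp^n .
\end{equation}

\subsection{Sums over a class}
Put $\Pi=\pi_K\otimes\Omega_0$, and let $\lambda(\fa)$ denote the Dirichlet
coefficients of $L(s,\Pi)$. By Blasius \cite{Bl}, $\Pi$ is tempered, so that
$\lambda(\fa)\ll N\fa^\eps$. Fix integral representatives $\fb$, prime to $\pp$,
for the ideal classes of $K$. Given $W\in C_c^\infty(K_\infty^\times)$ and an
integer $m\le 3n/2$, set
\[
S(\sigma,m)=\sum_{\alpha\in K^\times,\ \varpi^m\alpha\in\sigma U_n}
\frac{\lambda(\fa)}{N\fa^{1/2}}\,W(\alpha),\qquad \fa=\alpha\pp^m\fb^{-1}.
\]
Only integral $\fa$ contribute. They are prime to $\pp$, and have norm
$\asymp q^{2m}$. All of our estimates are uniform for $W$ in a bounded subset of
$C_c^\infty(K_\infty^\times)$.

Let $S^{\rm off}(\sigma,m)$ be the part of the sum with
$\alpha\notin F\alpha_0$. Counting points of $\pp^{-m}\Lambda_n(\sigma)$ gives
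the trivial bounds
\begin{equation}\label{trivial}
S^{\rm off}(\sigma,m)\ll Q^\eps q^{m-n},\qquad
S(\sigma,m)\ll Q^\eps(\mu^{-1}+q^{m-n}).
\end{equation}

We use the Kirillov model of $\Pi$ for the character $\psi\circ\im$. Let
$\Phi\in\Pi$ be the decomposable vector with the following components.
\begin{itemize}
\item At infinity, the function $W$.
\item At $\pp$, the characteristic function of $\OO^\times$.
\item At any other prime $w$ of $K$, the diagonal translate of the newvector
given by $y\mapsto\lambda(w^i)Nw^{-i/2}$, where
$i=\operatorname{ord}_w(y\fb^{-1})$.
\end{itemize}
The cusp form $\Phi$ is bounded, as is each of its archimedean derivatives. It
has the Fourier expansion $\Phi(z)=\sum_{\alpha\in K^\times}W_\Phi(a(\alpha)z)$.
Integrating term by term, we find
\begin{equation}\label{horo}
S(\sigma,m)=\int_\oo\Phi\big(a(\sigma^{-1}\varpi^{m-n})\,u(s)\,a^n\big)\,ds .
\end{equation}
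Indeed, the component at $\pp$ forces $\varpi^m\alpha\in\OO^\times$, and the
integral forces $\im(\varpi^m\alpha\sigma^{-1})\in\pp^n$.

\section{Mean values of horocycle integrals}

\subsection{Decoupling over $F_\pp$}
Let $L\ge0$, and let $c$ be a locally constant function on $\oo$. For a ball $I$
of level at most $L$, put
\[
E_I(t)=\int_Ic(s)\psi(t_1s+t_2s^2)\,ds,\qquad
[I]=\Big(\sum_{I'\subset I\text{ of level }L}\|E_{I'}\|_6^2\Big)^{1/2}.
\]
Here $t$ ranges over $(\pp^{-2L})^2$, with its probability measure. Let $D(L)$
be the least constant such that $\|E_\oo\|_6\le D(L)[\oo]$ for all $c$.

\begin{lemma}\label{decoupling}
We have $D(L)\ll q^{\eps L}$.
\end{lemma}

This is the nonarchimedean form of the theorem of \cite{BD} for the parabola. In
order to cover every $F_\pp$, we include the efficient congruencing proof,
following Wooley \cite{Wo} and Li \cite{Li}.

\begin{proof}
A translation in $t$ can be absorbed into $c$. By Minkowski's inequality, the
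defining bound therefore holds on any finite union of translates of
$(\pp^{-2L})^2$. Substituting $s=s_0+\varpi^bs'$ then gives
$\|E_I\|_6\le D(L-b)[I]$ for $I$ of level $b$.

For $1\le i,b\le L$, let $M(i,b)$ be the least constant such that
\[
\int|E_I|^2|E_J|^4\le M(i,b)^6[I]^2[J]^4
\]
whenever $I$ and $J$ have levels $i$ and $b$ and lie in different classes modulo
$\pp$. We claim that
\begin{align}
D(L)&\le D(L-1)+q^2M(1,1),\label{d1}\\
M(i,b)&\ll M(2b,b)\qquad(i\le 2b\le L),\label{d2}\\
M(i,b)&\le M(b,i)^{1/2}D(L-b)^{1/2}.\label{d3}
\end{align}
The first follows from the pointwise bound
\[
|E_\oo|\le\max_I|E_I|+q\max_{I\ne J}|E_I|^{1/3}|E_J|^{2/3},
\]
where $I,J$ have level one. For the second, fix $s_0\in J$ and cut $I$ into
balls of level $2b$. The integral of $E_{I'}\overline{E_{I''}}|E_J|^4$ vanishes
unless $(s'-s_0)^2\equiv(s''-s_0)^2\bmod\pp^{2b}$ for $s'\in I'$ and
$s''\in I''$. Since $s'-s_0$ is a unit, each $I'$ allows only $O(1)$ balls
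$I''$, which gives \eqref{d2}. The third is the Cauchy-Schwarz inequality.

Suppose now that $D(L)\ll q^{\beta L}$ with $0<\beta\le1/2$; this is trivially
true for $\beta=1/2$. H\"older's inequality gives $M(i,b)\ll q^{\beta L}$ for
all $i,b$. Put $N=\lceil2/\beta\rceil$ and $b=\lfloor L/2^{N+1}\rfloor$, with
$L$ large. Write $M_r=M(2^{r+1}b,2^rb)$. By \eqref{d3} and \eqref{d2},
\[
M_r\ll M_{r+1}^{1/2}\,q^{\beta(L-2^rb)/2}\qquad(0\le r<N).
\]
Hence $M_0\ll q^{\beta L-N\beta b/2}\le q^{\beta L-b}$. Cutting $J$ into balls
of level $b$, we get
\[
M(1,1)\le q^{b/2}M(1,b)\ll q^{b/2}M_0\ll q^{\beta L-b/2}.
\]
By \eqref{d1}, we may replace $\beta$ with $\beta-2^{-N-2}$. This gain is
bounded below as long as $\beta$ is, so the admissible exponents have infimum
zero.
\end{proof}

\subsection{The sixth moment}
For $j\ge0$, define
\[
R_j(z)=\int_\oo\Phi(z\,u(s)\,a^j)\,ds .
\]

\begin{proposition}\label{sixth}
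For any $\SL(K_\pp)$-invariant probability measure on
$\GL(K)\backslash\GL(\AK)$, we have $\|R_j\|_6\ll q^{-j/2+\eps j}$, uniformly in
the measure. The same holds for any fixed archimedean derivative of $R_j$.
\end{proposition}

\begin{proof}
We use only that $\Phi$ is bounded and has the given component at $\pp$, so the
argument applies to derivatives too. Fix $L\ge1$ with $D(L)\le q^{\eps L}$. We
may take $j$ large in terms of $L$.

Split the component at $\pp$ into the characteristic functions of the cosets
$\xi+\pp^{2L}\OO$. The integral defining $R_j$ kills such a piece unless
$\im\xi\in\pp^{2L}$. So it suffices to treat one piece, with $\xi\in\oo^\times$.
Calling this piece $\Phi$, we have
\begin{equation}\label{freq}
\Phi(z\,u(\theta t))=\psi(\xi t)\Phi(z)\qquad(t\in\pp^{-2L}).
\end{equation}
For $t=(t_1,t_2)\in(\pp^{-2L})^2$, put
\[
w(t)=\begin{pmatrix}A&0\\-\theta\varpi^jt_2&A^{-1}\end{pmatrix}\in\SL(K_\pp),
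\qquad A=1+\tfrac12\theta\varpi^jt_1 .
\]
Multiplying out, we find for $s\in\oo$ that
\[
a^{-j}u(-s)\,w(t)\,u(s)a^j\equiv u\big(\theta(t_1s+t_2s^2)\big)
\pmod{\pp^{j-O_L(1)}}.
\]
Since $\Phi$ is smooth at $\pp$, there is a $j_0=j_0(L)$ such that \eqref{freq}
gives
\[
R_j(z\,w(t))=\int_\oo\Phi(z\,u(s)a^j)\,\psi\big(\xi(t_1s+t_2s^2)\big)\,ds
\qquad(j\ge j_0).
\]
The same identity holds for the partial integral $R_{j,I}$ taken over a ball
$I$. Apply the definition of $D(L)$ for each $z$, and then integrate over $z$.
Minkowski's inequality and the invariance of the measure under $w(t)$ give
\begin{equation}\label{step}
\|R_{j,I}\|_6^2\le D(L)^2\sum_{I'\subset I\text{ of level }i+L}\|R_{j,I'}\|_6^2
\end{equation}
for $I=\oo$ and $i=0$.

If $I=s_0+\pp^i$, then $R_{j,I}(z)=q^{-i}R_{j-i}(z\,u(s_0)a^i)$, and the
translate of our measure by $u(s_0)a^i$ is again invariant. So \eqref{step}
holds for every $I$ of level $i\le j-j_0$. Iterate it until $i=j-O_L(1)$, and
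then use $R_{j,I}\ll q^{-i}$. This gives $\|R_j\|_6\ll D(L)^{j/L}q^{-j/2}$.
\end{proof}

\section{Cancellation in a ring class}

\subsection{The general bound}

\begin{theorem}\label{class}
For all $\sigma\in\OO^\times$ and $m\le3n/2$, we have
$S(\sigma,m)\ll Q^\eps\mu_n(\sigma)^{-1/6}$.
\end{theorem}

By \eqref{trivial}, we may assume that $m\ge n/2$. Choose $j=n/2+O(1)$ such that
$m-j=2i$ is even. For $s\in\oo$, put
\[
z_s=\varpi^{-i}a(\sigma^{-1}\varpi^{m-n})\,u(s)\,a^{n-j}\in\GL(K_\pp).
\]
Then $\det z_s=\sigma^{-1}$, and \eqref{horo} gives
\begin{equation}\label{arcs}
|S(\sigma,m)|\le q^{j-n}\sum_{s\in\oo/\pp^{n-j}}|R_j(z_s)|.
\end{equation}
For a row vector $v=(x,y)$, we have
\begin{equation}\label{vz}
vz_s=\big(x\sigma^{-1}\varpi^i,\ (x\sigma^{-1}\varpi^{m-n}s+y)\varpi^{-i}\big).
\end{equation}
Hence the form $h(x,y)=\im(x\bar y)$ satisfies
$h(vz_s)=\im(x\bar y\sigma^{-1})$, independently of $s$.

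Let $\mathcal Z$ be the quotient of $\{z\in\GL(\AK):\det z=\sigma^{-1}\}$ by
$\SL(K)$, with its $\SL(\AK)$-invariant probability measure. For an adelic
vector $v$, let $|v|$ be the product over all places of $K$ of the larger of the
normalized absolute values of its coordinates. Put
\[
Y(z)=\max_{v\in K^2\setminus\{0\}}|vz|^{-1}.
\]
Minkowski's theorem gives $Y(z)\gg1$. The product formula gives
\begin{equation}\label{two}
|vz|\,|v'z|\gg1\qquad\text{for linearly independent }v,v'\in K^2 .
\end{equation}
The next lemma is the usual nondivergence argument of Dani and Margulis.

\begin{lemma}\label{cusp}
The set of $s\in\oo$ with $Y(z_s)\ge Y$ has measure $O(Y^{-1/2})$.
\end{lemma}

\begin{proof}
By \eqref{vz}, the function $f_v(s)=|vz_s|$ is a constant times a product of two
functions $\max(c,|As+B|)$ with $A,B\in\overline F_\pp$, one for each embedding
of $K$. On any ball, such a factor is less than $t$ times its supremum on a
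proportion $O(t)$ of the ball. Its supremum grows by a factor of at most $q$ on
passing to the next larger ball. It follows that $f_v\le t\sup f_v$ on a
proportion $O(t^{1/2})$ of any ball, and that $\sup f_v$ is comparable to the
product of the two suprema. In particular
\[
\sup_\oo f_v\gg q^{2i}\min(1,q^{2(n-m)})\,|v|\gg1,
\]
since $|v|\ge1$ and $n/2\le m\le3n/2$.

Fix $c_0>0$ small. Consider, for all lines $Kv$, the maximal balls on which
$f_v\le c_0$. These are disjoint by \eqref{two}. They are proper subsets of
$\oo$, so $\sup f_v\gg c_0$ on each of them. For large $Y$, every $s$ with
$f_v(s)\le1/Y$ lies in such a ball, and these $s$ fill a proportion
$O(Y^{-1/2})$ of it.
\end{proof}

Let $\mathcal K(c)$ be the principal congruence subgroup of level $\pp^c$ in
$\SL(\OO)$. Fix $c\ge1$ such that $\mathcal K(c)$ fixes $\Phi$. Then $R_j$ is
right invariant under
\[
B=\big(\SL(\oo)\cap\mathcal K(c)\big)\,\mathcal K(j+c).
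\]
This is clear for the second factor. For $b$ in the first factor, we have
$b\,u(s)=u(s')b'$, where $s\mapsto s'$ is an isometry of $\oo$ and
$b'\in\mathcal K(c)$ is lower triangular. Then $a^{-j}b'a^j\in\mathcal K(c)$, as
required.

Let $\BB\subset\SL(\AK)$ be the product of $B$, a fixed compact neighbourhood of
$1$ in $\SL(K_\infty)$, and a fixed open subgroup of
$\prod_{w\nmid\pp}\SL(\OO_{K_w})$ which fixes $\Phi$. Note that
$\vol(\BB)\asymp q^{-3j}$. The following is our spacing estimate.

\begin{lemma}\label{spacing}
Let $\det z=\sigma^{-1}$ and $Y=Y(z)$. The number of pairs $(s,\gamma)$ with
$0\ne s\in\oo/\pp^{n-j}$, $\gamma\in\SL(K)$ and $\gamma z\in z_s\BB$ is
$O(Q^{1/2+\eps}Y^2/\mu)$.
\end{lemma}

\begin{proof}
If there is such a pair, then $Y\le Q^{O(1)}$. Consider the $\OO_K$-lattice of
those $v\in K^2$ for which $vz$ is integral at all finite places, embedded by
$v\mapsto vz_\infty$. It has covolume $\asymp1$. As in Lemma \ref{lattice}, its
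successive minima are $\asymp Y^{-1/2g}$ and $\asymp Y^{1/2g}$, each $2g$ times.
So it contains a vector $v_0$ of length $O(Y^{1/2g})$, not proportional to a
shortest vector, such that the first coordinate of $v_0z_\pp$ lies in
$\OO^\times$. By \eqref{two}, we have $|v_0z|\gg1$.

Given a pair with $\gamma z=z_sb$, put $v=(x,y)=v_0\gamma^{-1}$. Then
$vz_s=v_0zb^{-1}$. Hence:
\begin{itemize}
\item $x$ and $y$ are integral away from $\pp$, and of length $O(Y^{1/2g})$;
\item $vz_s\in\OO^\times\times\OO$ at $\pp$;
\item $h(vz_s)\equiv h(v_0z_\pp)\bmod\pp^j$, since $\SL(\oo)$ preserves $h$.
\end{itemize}
By \eqref{vz}, the second property shows that $x\in\varpi^{-i}\OO^\times$ and
$y\in\pp^{i+j-n}\OO$. It also shows that $v$ determines $s$ modulo $\pp^{n-j}$,
and that $y\ne0$, since $s\ne0$.

Thus $\beta=x\bar y$ is a nonzero element of $\pp^{j-n}\OO_K$ of length
$O(Y^{1/g})$, and $\im(\beta\sigma^{-1})$ is prescribed modulo $\pp^j$. So
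$\beta$ lies in a fixed translate of $\pp^{j-n}\Lambda_n(\sigma)$. This lattice
has covolume $\asymp1$ and minimum $\gg\mu Q^{-1/2}$. By Lemma \ref{lattice},
there are $O(Y^2Q^{1/2}/\mu)$ choices of $\beta$. For each of them, the divisor
bound leaves $O(Q^\eps)$ choices of the ideal $(x)$. The archimedean absolute
values of $x$ lie between $Q^{-O(1)}$ and $Q^{O(1)}$, so each ideal has
$O(Q^\eps)$ possible generators $x$.

It remains to see that each $v$ comes from $O(1)$ elements $\gamma$. If $\gamma$
and $\gamma'$ give the same $v$, then $\gamma^{-1}\gamma'=1+t\,v_0^*v_0$ with
$t\in K$, where $(x,y)^*$ denotes the column vector $(y,-x)$. Moreover,
\[
z^{-1}\gamma^{-1}\gamma'z=1+t\sigma\,(v_0z)^*(v_0z)
\]
lies in a fixed compact set. This confines $t$ to an adelic box of volume
$O(|v_0z|^{-2})=O(1)$, which contains $O(1)$ elements of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
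The term $s=0$ contributes $O(Q^{-1/2})$ to \eqref{arcs}. For the other terms,
Sobolev's inequality gives
\[
|R_j(z_s)|\ll\sum_\partial\vol(\BB)^{-1}\int_\BB|\partial R_j(z_sb)|\,db,
\]
where $\partial$ runs over a fixed finite set of archimedean derivatives. For
dyadic $Y\gg1$, let $\omega_Y(z)$ be $q^{j-n}\vol(\BB)^{-1}$ times the number of
pairs as in Lemma \ref{spacing} with $Y\le Y(z_s)<2Y$. Unfolding, we obtain
\[
S(\sigma,m)\ll Q^{-1/2}
+\sum_\partial\sum_Y\int_{\mathcal Z}|\partial R_j|\,\omega_Y .
\]
On the support of $\omega_Y$ we have $Y(z)\asymp Y$. Lemmas \ref{cusp} and
\ref{spacing} therefore give $\|\omega_Y\|_1\ll Y^{-1/2}$ and
$\|\omega_Y\|_\infty\ll Q^\eps q^{3j}Y^2/\mu$. By H\"older's inequality and
Proposition \ref{sixth}, each integral is at most
\[
\|\partial R_j\|_6\,\|\omega_Y\|_1^{5/6}\,\|\omega_Y\|_\infty^{1/6}
\ll Q^\eps\,Y^{-1/12}\mu^{-1/6}.
\]
Summing over $Y$ completes the proof.
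\end{proof}

\subsection{Classes with a very short vector}
When $\mu$ is small, the line $F\alpha_0$ can make a large contribution. We need
only a crude bound for the remaining terms.

\begin{proposition}\label{major}
There is a $c>0$, depending on the fixed data, such that
\[
S^{\rm off}(\sigma,m)\ll P^{O(1)}Q^{-c},\qquad P=2+\mu q^{|m-n|}.
\]
\end{proposition}

\begin{proof}
We may assume that $m\ge0$. Group the terms according to the value of
$r=\im(\alpha\bar\alpha_0)\in F^\times$. This value lies in $\pp^{n-m}$ times a
fixed fractional ideal, and has length $O(\mu^{1/g})$. So there are $P^{O(1)}$
values of $r$, each with denominator $P^{O(1)}$.

Fix $r$, and write $\varpi^m\alpha\sigma^{-1}=x+y\theta$. By \eqref{short},
$yx_0=xy_0+\varpi^mr/(\sigma\bar\sigma)$. The condition $y\in\pp^n$ therefore
depends only on $\varpi^m\alpha$ modulo $\pp^l\OO$. Detect it with the
$q^{2l}\ll P^2$ additive characters of $\OO/\pp^l\OO$, and use the Fourier
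expansion of $\Phi$. This reduces us to bounding
\[
\int_{F\backslash\AF}
\Phi\big(u(x)\,a(\bar\alpha_0^{-1})\,a^mu(t)\big)\psi(-rx)\,dx,
\qquad t\in\pp^{-l}\OO .
\]
Put $i=\lfloor m/2\rfloor$ and $a'=\operatorname{diag}(\varpi^i,\varpi^{-i})$.
Up to a factor of modulus one, this integral equals
\[
J=\int_{F\backslash\AF}f(u(x)a')\psi(-rx)\,dx,\qquad
f(z)=\Phi\big(z\,a(\bar\alpha_0^{-1})a^{m-2i}u(t)\big).
\]
Here $f$ is a bounded function on $\SL(F)\backslash\SL(\AF)$, and its
archimedean first derivatives are at most $P^{O(1)}$. It is fixed by a principal
congruence subgroup $V\subset\SL(\widehat\OO_F)$ of index $P^{O(1)}$. We take
the level of $V$ to be divisible by $\pp$, and such that $\psi(rx)=1$ whenever
$u(x)\in V$.

We now thicken the orbit in the standard way. Replacing $u(x)a'$ by $u(x)va'$
with $v\in V$ does not change $J$. Indeed, away from $\pp$ the element $v$
commutes with $a'$. At $\pp$ we have $v=u(x')v'$ with $v'$ lower triangular, and
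$a'^{-1}v'a'\in V$. Average over $V$, and over the ball of radius $\delta$ about
$1$ in $\SL(F_\infty)$. This gives
\[
J=\langle a'f,f_1\rangle+O(\delta P^{O(1)}),
\]
where $f_1$ is $V$-invariant and bounded by $(P/\delta)^{O(1)}$. Since $r\neq0$,
the function $f_1$ has mean zero. The spectral gap for $\SL(F_\pp)$ on functions
of mean zero (\cite{GJ}, see \cite[\S9]{Ve}) provides a $c_1>0$ such that
\[
\langle a'f,f_1\rangle\ll[\SL(\oo):V_\pp]\,q^{-c_1i}\,\|f\|_2\|f_1\|_2 .
\]
We conclude by taking $\delta$ to be a small negative power of $q^i$, and noting
that $q^m\gg Q/P$.
\end{proof}

\section{Nonvanishing on flats}

We now prove Theorem \ref{A}. Put $\kappa=1-e/d$, so that $0\le\kappa<1/12$. Let
$\ell:\AK^\times\to\Gamma$ be the projection, written additively. We apply
$\ell$ to elements of $K_\pp^\times$, and to ideals prime to $\pp$.

The group $\OO^\times/\oo^\times$ has dimension $d$, and its image in $\Gamma$
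is open. If $e_\pp$ is the ramification index of $\pp$, the logarithm therefore
shows that
\begin{equation}\label{comm}
p^{\lfloor n/e_\pp\rfloor+c}\,\Gamma\subset\ell(U_n)\subset
p^{\lfloor n/e_\pp\rfloor-c}\,\Gamma
\end{equation}
for a constant $c$. Hence for $n'\le n$, the fibres of
$U_{n'}/U_n\to\Gamma/\ell(U_n)$ have $O(q^{\kappa(n-n')})$ elements.

\subsection{Sparsity of short vectors}

\begin{lemma}\label{sparse}
Let $\gamma\in\Gamma$ and $1\ll M\ll q^{n/2}$.
\begin{itemize}
\item[(i)] The elements $\alpha\in\OO_K\cap\OO^\times$ with $\|\alpha\|\le M$
and $\ell(\alpha_\pp)\in\gamma+\ell(U_n)$ lie on $O(M^{2\kappa})$ lines
$F\alpha$.
\item[(ii)] There are $O(M^{2\kappa+\eps})$ classes $\sigma\in\OO^\times/U_n$
with $\ell(\sigma)\in\gamma+\ell(U_n)$ and $\mu_n(\sigma)\le M$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Choose $n'\le n$ with $q^{n'}\asymp M^2$. The elements $\alpha$ fall into
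$O(M^{2\kappa})$ classes $\sigma U_{n'}$. By Lemma \ref{lattice}, the vectors of
$\Lambda_{n'}(\sigma)$ with $\|\alpha\|\le M$ lie on $O(1)$ lines.

(ii) By \eqref{short}, the line $F\alpha_0$ contains an element
$\alpha\in\OO_K\cap\sigma U_{n-l}$ with $\|\alpha\|\ll M/q^l$. For a given $l$,
part (i) with $n-l$ in place of $n$ leaves $O((M/q^l)^{2\kappa})$ lines. Each
line determines $\sigma$ modulo $U_{n-l}$, and so leaves $O(q^{\kappa l})$
classes $\sigma$. Now sum over those $l$ with $q^l\ll M$.
\end{proof}

Let $\TT$ be the group of fractional ideals of $K$ prime to $\pp$, modulo those
with $\fa=\bar\fa$. Then $\TT=\bigoplus_v\ZZ$, where $v\ne\pp$ runs over the
primes of $F$ which split in $K$. Since $\Gamma$ is torsion free, $\ell$ factors
through $\TT$. Let $|t|$ be the least norm of an integral ideal in the class
$t\in\TT$. Write this ideal as $\alpha\fb^{-1}$, with $\alpha$ adjusted by a
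unit of $K$ so that $\|\alpha\|^2\asymp|t|$. Lemma \ref{sparse}(i) then gives
\begin{equation}\label{count}
\#\{t\in\TT:\ |t|\le y,\ \ell(t)\in\gamma+\ell(U_n)\}\ll y^\kappa
\qquad(1\le y\le Q).
\end{equation}
Letting $n\to\infty$, we get the same bound for each fibre of $\ell$ and all
$y\ge1$.

For $t\in\TT$, put $Z_t(s)=\sum_{\fa\in t}\lambda(\fa)N\fa^{-1/2-s}$. This is an
Euler product over the primes $v\ne\pp$ of $F$. If all the data are unramified
at $v$ and $t$ has no component there, the factor at $v$ is
\[
L_v(1+2s,\pi,\operatorname{ad})\,L_v(1+2s,\eta)/\zeta_{F,v}(2+4s).
\]
The two $L$-functions in the numerator are entire and nonzero at $1$ (see
\cite{GJ}). Bounding the remaining factors by temperedness, we see that $Z_t$ is
holomorphic for $\Re s\ge-1/8$, where it satisfies
\begin{equation}\label{Z}
Z_t(s)\ll|t|^{-1/3}(1+|s|)^{O(1)}.
\end{equation}
Moreover $Z_0(0)\ne0$. Indeed, its factor at a nonsplit prime is
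$L(1/2,\Pi_w)$. At a split prime, $\Pi_{\bar w}$ is dual to $\Pi_w$, so the
factor is $\sum_i|\lambda(w^i)|^2Nw^{-i}$.

\subsection{The first moment}
Fix a surjection $\xi:\Gamma\to\ZZ_p$, and put $\nu_1=2c+1$, with $c$ an integer
as in \eqref{comm}. For large $\nu$, let
\[
\rho_\nu=\exp(2\pi i\,\xi/p^{\nu+\nu_1}),\qquad
\Xi_\nu=\{\rho_\nu\rho':\ \rho'\text{ a character of }\Gamma/p^\nu\Gamma\}.
\]
Let $\pp^n$ be the conductor of $\rho_\nu$. By \eqref{comm}, each $\rho'$ is
trivial on $U_{n-1}$, so every $\rho\in\Xi_\nu$ has conductor $\pp^n$. Also,
$\ell(U_n)$ has bounded index in $p^\nu\Gamma$.

For large $\nu$, the functions $L(s,\Pi\otimes\rho)$ with $\rho\in\Xi_\nu$ have
trivial Euler factor at $\pp$ and a common conductor $C\asymp Q^4$. Their
archimedean factor $L_\infty$ does not depend on $\rho$ or $\nu$, and neither
does their root number $(-1)^k$. To see the latter, note that a split place of
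$F$ contributes $1$, and that $\rho$ is trivial at each nonsplit place other
than $\pp$. If $\pp$ is nonsplit, stability under highly ramified twists
\cite[Proposition 3.8]{JL} shows that it contributes
$\epsilon(1/2,(\Omega_0\rho)_\pp)^2=1$.

\begin{proposition}\label{moment}
For each $b\in\TT$, we have
\[
\lim_{\nu\to\infty}\frac{1}{|\Xi_\nu|(\log\sqrt C)^k}
\sum_{\rho\in\Xi_\nu}\rho(b)^{-1}L^{(k)}(1/2,\Pi\otimes\rho)
=2\sum_{\ell(t)=\ell(b)}Z_t(0).
\]
\end{proposition}

\begin{proof}
The series converges absolutely by \eqref{count} and \eqref{Z}. Let $c_\nu(\fa)$
be the average of $\rho(b)^{-1}\rho(\fa)$ over $\Xi_\nu$. It vanishes unless
$\ell(\fa)\in\ell(b)+p^\nu\Gamma$, and it equals $1$ if $\ell(\fa)=\ell(b)$. By
the functional equation, the average of $\rho(b)^{-1}L^{(k)}(1/2,\Pi\otimes\rho)$
is
\begin{equation}\label{afe}
2\sum_{(\fa,\pp)=1}c_\nu(\fa)\frac{\lambda(\fa)}{N\fa^{1/2}}
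V\Big(\frac{N\fa}{\sqrt C}\Big),\qquad
V(y)=\frac1{2\pi i}\int_{(2)}\frac{L_\infty(1/2+s)}{L_\infty(1/2)}
\frac{y^{-s}\,ds}{s^{k+1}}.
\end{equation}
Here $y^jV^{(j)}(y)\ll_{j,A}(1+|\log y|)(1+y)^{-A}$. Fix a small $\tau>0$. Call
$\fa$ \emph{small} if its class $t$ satisfies $|t|\le Q^{2\tau}$, and
\emph{large} otherwise.

\emph{The small ideals.} Insert the definition of $V$, and move the contour to
$\Re s=-1/8$. By \eqref{Z}, the class $t$ contributes
\[
2c_\nu(t)\Big(Z_t(0)(\log\sqrt C)^k+O\big(|t|^{-1/3}(k+Q^{-1/4})\big)\Big).
\]
For fixed $t$ with $\ell(t)\ne\ell(b)$, we have $c_\nu(t)=0$ once $\nu$ is
large. By \eqref{count}, the sum of $|c_\nu(t)|\,|t|^{-1/3}$ over
$y<|t|\le Q^{2\tau}$ is $O(y^{-1/4})$, uniformly in $\nu$. So the small ideals
give the stated limit.

\emph{The large ideals.} Apply a smooth partition of unity into the ranges
$N\fa\asymp q^{2m}$. Those with $q^m>Q^{1+\tau}$ are negligible, which leaves
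$O(\log Q)$ values of $m$. Write $\fa=\alpha\pp^m\fb^{-1}$. To select the
generator $\alpha$, use a smooth function on $K_\infty^\times/\RR_{>0}$ of
compact support whose translates by $\OO_K^\times$ sum to $1$. The resulting
weights $W$, divided by $\log Q$, lie in a bounded subset of
$C_c^\infty(K_\infty^\times)$.

If $\varpi^m\alpha\in\sigma U_n$, then
$\ell(\fa)\equiv-\ell(\sigma)-\ell(\fb)$ modulo $\ell(U_n)$. For given $\fb$,
the weight $c_\nu(\fa)$ thus depends only on $\sigma$, and it confines
$\ell(\sigma)$ to $O(1)$ cosets of $\ell(U_n)$. Let $S^\sharp(\sigma,m)$ be the
part of $S(\sigma,m)$ coming from large ideals. It suffices to bound
$\sum_\sigma|S^\sharp(\sigma,m)|$ by a negative power of $Q$, where
$\ell(\sigma)$ runs over one such coset.

For a term $\alpha$ of $S(\sigma,m)$, let $H$ be the minimum of $\|\cdot\|$ on
the nonzero points of $F\alpha\cap\OO_K$. These points belong to
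$\Lambda_n(\sigma)$, so $H\ge\mu$. Since $\alpha$ lies in a fixed compact subset
of $K_\infty^\times$, we have $H^2\asymp|t|$, where $t$ is the class of $\fa$.
The terms on the line $F\alpha$ contribute $O(Q^\eps/H)$ in absolute value.
Finally, by Lemma \ref{lattice}, all small ideals come from the line
$F\alpha_0$.

If $\mu>Q^\tau$, these remarks and Theorem \ref{class} give
$S^\sharp(\sigma,m)\ll Q^\eps\mu^{-1/6}$. Sum over dyadic ranges of $\mu$ using
Lemma \ref{sparse}(ii). Since $2\kappa<1/6$, these classes contribute
\[
O\big(Q^{\eps-\tau(1/6-2\kappa)}\big).
\]

If $\mu\le Q^\tau$, then
$S^\sharp(\sigma,m)=S^{\rm off}(\sigma,m)+O(Q^{\eps-\tau})$. We also have
$S^{\rm off}(\sigma,m)\ll Q^{\eps-\tau}$. This follows from \eqref{trivial} when
$q^m\le Q^{1-\tau}$. Otherwise $P\ll Q^{2\tau}$, and it follows from Proposition
\ref{major}, provided that $\tau$ was chosen small enough. By Lemma
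\ref{sparse}(ii), these classes contribute $O(Q^{\eps-\tau(1-2\kappa)})$. Taking
$\eps$ small finishes the proof.
\end{proof}

\subsection{The main term}

\begin{lemma}\label{mainterm}
There exists $b\in\TT$ such that $\sum_{\ell(t)=\ell(b)}Z_t(0)\ne0$.
\end{lemma}

\begin{proof}
Write $f(t)=Z_t(0)/Z_0(0)=\prod_vf_v(t_v)$, with $f_v(0)=1$. If $v=w\bar w$,
then the series $\sum_{i\in\ZZ}f_v(i)z^i$ is, for $|z|=1$, a nonzero multiple of
\[
\Big(\sum_{i\ge0}\lambda(w^i)Nw^{-i/2}z^i\Big)
\Big(\sum_{i\ge0}\lambda(\bar w^i)Nw^{-i/2}z^{-i}\Big).
\]
This is the reciprocal of a Laurent polynomial. So $f_v$ has a finitely
supported inverse under convolution. Consequently, for any finite set $\Sigma$
of split primes, some finite linear combination of translates of $f$ agrees with
$f$ on $\{t:t_v=0\text{ for }v\in\Sigma\}$ and vanishes elsewhere.

Suppose that the lemma is false. Then every translate of $f$ has sum zero over
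$\ker\ell$, and hence
\[
\sum_{t\in\ker\ell,\ t_v=0\ (v\in\Sigma)}f(t)=0 .
\]
As $\Sigma$ grows, the left side tends to $f(0)=1$ by absolute convergence. This
is a contradiction.
\end{proof}

By Proposition \ref{moment} and Lemma \ref{mainterm}, each $\Xi_\nu$ with $\nu$
large contains a character $\rho$ with
$L^{(k)}(1/2,\pi\times\Omega_0\rho)\ne0$. The sets $\Xi_\nu$ are disjoint, so
Theorem \ref{A} follows.

\section{Zeros of $p$-adic interpolation series}\label{zeros}

Assume Hypotheses \ref{pi} and \ref{ord}. We first check that the exceptional
characters of $X$ are, up to a finite set, the common zeros of a family of
elements of $R[[X]]$. Here $R$ is the ring of integers of a finite extension of
$\QQ_p$.

\subsection{The case of $k=0$}
In \cite[\S4.1]{VO}, an element $\vartheta\in R[[X]]$ is constructed from an
eigenform $\varphi$ on a definite quaternion algebra and a sequence of points
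$x_n$ of conductor $\pp^n$. Its value at a character $\Omega$ of large conductor
$\pp^n$ is a nonzero multiple of the period
\begin{equation}\label{period}
\sum_{\sigma\in X_n}\Omega(\sigma)\varphi(\sigma\star x_n).
\end{equation}
By the explicit form of Waldspurger's formula (see \cite{VO}, \cite{CST}), this
period vanishes if and only if $\Omega$ is exceptional. So the single element
$\vartheta$ suffices.

\subsection{The case of $k=1$}
Now $\varphi$ is a map from a Shimura curve to the abelian variety $A$ attached
to $\pi$, and $\varphi(x_n)\in A(K_n)$. By the Gross-Zagier formula
(\cite{YZZ}, \cite{CST}), a character $\Omega$ of large conductor $\pp^n$ is
exceptional if and only if \eqref{period} vanishes in the $\pi$-component of
$A(K_n)\otimes\overline\QQ$.

Let $\mathcal A=\bigcup_nA(K_n)$. The primes $v\ne\pp$ which are inert in $K/F$
split completely in each $K_n/K$. Reduction at two such primes shows that
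$\mathcal A_{\rm tors}$ is finite, of order $N$ say. If a multiple of
$x\in\mathcal A$ lies in $A(K_n)$, then the conjugates of $x$ over $K_n$ differ
from $x$ by torsion points, and so $Nx\in A(K_n)$. Thus
$\mathcal A/\mathcal A_{\rm tors}$ is an increasing union of finitely generated
saturated subgroups, and is therefore free.

Take any homomorphism $\mathcal A\to\ZZ$, extend scalars to $R$, and compose
with a fixed integral multiple of the projection to the $\pi$-component.
Applying this map to the distribution of \cite[\S4.2]{VO} gives an element of
$R[[X]]$. By freeness, these elements all vanish at $\Omega$ exactly when the
$\pi$-component of \eqref{period} does.

\subsection{Proof of Theorem \ref{B}}
By Monsky's theorem (\cite{Mo}, see also \cite{Se}), the finite order characters
at which an ideal of $R[[\ZZ_p^d]]$ vanishes form a finite union of flats. Apply
this to each character of the torsion subgroup of $X$. We find that the
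exceptional set agrees, up to a finite set, with a finite union of flats. By
Theorem \ref{A}, each of these has dimension $e\le11d/12$. By \eqref{comm}, a
flat of dimension $e$ contains $O(q^{ne/d})$ characters of $X_n$. Since
$|X_n|\asymp q^n$, this proves (i).

For (ii), the theorems of Nekov\'a\v r (\cite{Ne2} for $k=0$, \cite{Ne1} for
$k=1$) show that a nonexceptional character of $X_n$ occurs in
$E(K_n)\otimes\CC$ with multiplicity exactly $k$. It remains to bound the other
multiplicities uniformly. The dual of the $p^\infty$-Selmer group of $E$ over
$\bigcup_nK_n$ is finitely generated over $\ZZ_p[[X]]$. As the torsion of $E$ in
the tower is finite, this module surjects onto
$\operatorname{Hom}(E(K_n),\QQ_p)$ after inverting $p$. Every multiplicity is
thus at most its number of generators, and (ii) follows from (i). \qed

\subsection{Exceptional flats of dimension $d/2$}
The following observation is probably known to experts.

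\begin{proposition}\label{example}
For each $d\equiv2\bmod4$, there exist data satisfying Hypotheses \ref{pi} and
\ref{ord} for which $X$ has a flat of dimension $d/2$ consisting of exceptional
characters.
\end{proposition}

\begin{proof}
Let $E/\QQ$ be an elliptic curve without complex multiplication. Let $M$ be an
imaginary quadratic field in which all the bad primes of $E$ split. Let $F$ be a
real cyclic field of degree $d$, and $F'$ its subfield of degree $d/2$. Choose a
good ordinary prime $p$ which is inert in $F$. Put $K=FM$ and $K'=F'M$, and let
$\pi$ correspond to $E/F$.

The ring class twists of $p$-power conductor have root number $(-1)^d=1$ over
$K$, and $(-1)^{d/2}=-1$ over $K'$ (see \cite[Lemma 1.1]{CV}). Let $\rho$ be a
finite order character of the anticyclotomic $\ZZ_p^{d/2}$-extension of $K'$.
Then $L(s,\pi\times(\rho\circ N_{K/K'}))$ is a product of two entire
$L$-functions over $K'$, one of which is the twist of $E/K'$ by $\rho$. This
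factor vanishes at the centre. Hence all the characters $\rho\circ N_{K/K'}$ are
exceptional, and they form a flat of dimension $d/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{As} E. Assing, \emph{Unipotent mixing for general moduli},
arXiv:2411.04518.

\bibitem{Bl} D. Blasius, \emph{Hilbert modular forms and the Ramanujan
conjecture}, in Noncommutative geometry and number theory, Vieweg, 2006.

\bibitem{BM} V. Blomer and P. Michel, \emph{The unipotent mixing conjecture},
J. Anal. Math. 151 (2023).

\bibitem{BI} E. Bombieri and H. Iwaniec, \emph{On the order of
$\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa 13 (1986).

\bibitem{Bo} J. Bourgain, \emph{Decoupling, exponential sums and the Riemann
zeta function}, J. Amer. Math. Soc. 30 (2017).

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling
conjecture}, Ann. of Math. 182 (2015).

\bibitem{CST} L. Cai, J. Shu and Y. Tian, \emph{Explicit Gross-Zagier and
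Waldspurger formulae}, Algebra Number Theory 8 (2014).

\bibitem{Co} C. Cornut, \emph{Mazur's conjecture on higher Heegner points},
Invent. Math. 148 (2002).

\bibitem{CV} C. Cornut and V. Vatsal, \emph{Nontriviality of Rankin-Selberg
$L$-functions and CM points}, in $L$-functions and Galois representations,
Cambridge Univ. Press, 2007.

\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic
representations of ${\rm GL}(2)$ and ${\rm GL}(3)$}, Ann. Sci. \'Ecole Norm.
Sup. 11 (1978).

\bibitem{JL} H. Jacquet and R. Langlands, \emph{Automorphic forms on
${\rm GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{Kh} I. Khayutin, \emph{Joint equidistribution of CM points}, Ann. of
Math. 189 (2019).

\bibitem{Ki} K.-S. Kim, \emph{Mixing of ring class packets on quaternionic
quotients}, arXiv:2612.43346.

\bibitem{Li} Z. K. Li, \emph{An $l^2$ decoupling interpretation of efficient
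congruencing: the parabola}, Rev. Mat. Iberoam. 37 (2021).

\bibitem{Lin} Z. Lin, \emph{Polynomial effective density in quotient of
$\SL(\QQ_p)\times\SL(\QQ_p)$}, arXiv:2404.13931.

\bibitem{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Effective
equidistribution for some one parameter unipotent flows}, arXiv:2211.11099.

\bibitem{Ma} B. Mazur, \emph{Modular curves and arithmetic}, Proc. ICM (Warsaw,
1983).

\bibitem{MV} P. Michel and A. Venkatesh, \emph{Equidistribution, $L$-functions
and ergodic theory: on some problems of Yu.~Linnik}, Proc. ICM (Madrid, 2006).

\bibitem{Mo} P. Monsky, \emph{On $p$-adic power series}, Math. Ann. 255 (1981).

\bibitem{Ne1} J. Nekov\'a\v r, \emph{The Euler system method for CM points on
Shimura curves}, in $L$-functions and Galois representations, Cambridge Univ.
Press, 2007.

\bibitem{Ne2} J. Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer
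groups for Hilbert modular forms of weight two}, Canad. J. Math. 64 (2012).

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over
curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).

\bibitem{Ro} D. Rohrlich, \emph{On $L$-functions of elliptic curves and
anticyclotomic towers}, Invent. Math. 75 (1984).

\bibitem{Se} V. Serban, \emph{An infinitesimal $p$-adic multiplicative
Manin-Mumford conjecture}, J. Th\'eor. Nombres Bordeaux 30 (2018).

\bibitem{Te} N. Templier, \emph{A nonsplit sum of coefficients of modular
forms}, Duke Math. J. 157 (2011).

\bibitem{VO} J. Van Order, \emph{$p$-adic interpolation of automorphic periods
for $\GL$}, arXiv preprint, 2014.

\bibitem{Va} V. Vatsal, \emph{Uniform distribution of Heegner points}, Invent.
Math. 148 (2002).

\bibitem{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds
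and subconvexity}, Ann. of Math. 172 (2010).

\bibitem{Wo} T. Wooley, \emph{Nested efficient congruencing and relatives of
Vinogradov's mean value theorem}, Proc. Lond. Math. Soc. 118 (2019).

\bibitem{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross-Zagier formula
on Shimura curves}, Ann. of Math. Stud. 184, Princeton Univ. Press, 2013.

\end{thebibliography}

\end{document}
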